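# ℓ-modular blocks of tame $p$-adic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over a non-archimedean local field of odd residual characteristic $p$. Suppose that $G$ splits over a tame extension of ramification index $e$, and let $W$ be its absolute Weyl group. For $p\nmid|W|$ and $\ell\nmid pe|W|$, we parametrise all blocks of the categories of smooth $\overline{\mathbb F}_\ell$- and $\overline{\mathbb Z}_\ell$-representations of $G$, and give a projective generator of each.

## 1 Introduction

### 1.1 Background

#### 1.1.1 History

Let $G$ be the group of points of a connected reductive group over a local field $F$ with residue field $\mathbb F_q$ of characteristic $p$. Bernstein [Be84] showed that the blocks of complex representations of $G$ are indexed by inertial classes of supercuspidal pairs. Over $R=\overline{\mathbb F}_\ell$ or $\overline{\mathbb Z}_\ell$, with $\ell\ne p$, a description of the same shape holds for $\mathrm{GL}_n$ [Vi98, He16]. It also holds for the inner forms of $\mathrm{GL}_n$ over $\overline{\mathbb F}_\ell$ [SS16].

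It fails in general. Cui [Cu23] determined the blocks of $\mathrm{SL}_n(F)$ for $p>n$. They are unions of supercuspidal classes, governed by the *$\ell$-parablocks* of a finite group. Lanard [La23] determined the unipotent blocks of simply connected groups by means of the closely related $(d,1)$-series. Blocks of classical groups, in particular over $\overline{\mathbb Z}[1/p]$, are studied in [HKSS]. Here we treat all tame groups and all depths, for primes $\ell$ as in the abstract.

#### 1.1.2 Reduction to depth zero

Suppose that $G$ is tame, $p$ is odd and $p\nmid|W|$. Dat and Fintzen [DF26] construct an equivalence
$$\mathrm{Rep}_R(G)\simeq\prod_{(\phi,I)}\mathrm{Rep}^0_R(G_{\phi,I}).\tag{1}$$
Here $\phi$ is a wild inertia parameter, $I$ is a cohomological invariant, $G_{\phi,I}$ is a twisted Levi subgroup, and $\mathrm{Rep}^0$ is the depth zero category. The factors are blocks over $\overline{\mathbb Z}[1/p]$, but usually not over $R$. To decompose them one must allow ramified groups, disconnected centres and disconnected facet stabilisers, even if $G$ is split and simply connected.

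Let $\Omega$ be the quotient of a group by the subgroup generated by its parahoric subgroups. If $\ell\nmid pe|W|$, every $G_{\phi,I}$ satisfies:

**(H)** *$p$ is odd, $\ell\neq p$, and neither prime divides the order of the Weyl group or of the torsion subgroup of $\Omega$.*

Indeed, a prime dividing the order of this torsion subgroup divides the order of $\pi_1$ of the derived group, or the order of the image of inertia acting on a maximal torus. From now on $G$ denotes a group satisfying (H).

### 1.2 Main results

#### 1.2.1 Classes

Fix a chamber of the building. In §3.2 we enlarge the reductive quotients at its faces $\sigma$, compatibly, to finite groups $N_\sigma$ having the character theory of groups with connected centre. A group $E=\mathcal D^\vee\rtimes\Omega$ acts on this system, where $\mathcal D^\vee$ is a finite group of linear characters.

A **node** is a pair $(\sigma,\chi)$, where $\chi$ is an irreducible **$\ell'$-character** of $N_\sigma$, that is, one in the Lusztig series of an $\ell'$-element. Jordan decomposition labels $\chi$ by $\bigotimes_j\rho_j$. The **components** $\rho_j$ are unipotent characters of the $\mathbb F_q$-simple **factors** $\mathsf H_j$ of an endoscopic group $\mathsf H$.

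Two nodes are **adjacent** if one occurs in a Harish-Chandra restriction of the other. Adjacency generates an equivalence relation, whose equivalence classes we call **classes**. To a class $\mathfrak c$ we attach a finite subgroup $E[\mathfrak c]\subset E$ and a twisted group algebra $\mathcal A(\mathfrak c)$ of it. The depth zero Bernstein components over $\overline{\mathbb Q}_\ell$ whose types are $\ell'$-characters correspond to the $E$-orbits of pairs $(\mathfrak c,\xi)$ with $\xi\in\operatorname{Irr}\mathcal A(\mathfrak c)$. This much is a reformulation of [Mo99].

#### 1.2.2 The blocks

Write $\mathsf H_j$ as a restriction of scalars from $\mathbb F_{q_j}$, up to isogeny. Let $d$ and $d_j$ be the orders of $q$ and $q_j$ modulo $\ell$. The **principal parablock** of $\mathsf H_j$ is the smallest set of unipotent characters which contains $1$ and is a union both of Harish-Chandra series and of unipotent parts of blocks. It is computed for all types in [La23, §3]. In the classical types, a character outside the principal series belongs to it exactly in the following cases.

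| Factor | Size of the cuspidal support | Condition |
|---|---|---|
| $B_n,\ C_n$ | $t(t+1)$ | $d_j$ even, $n\ge t(t-1)+d_j/2$ |
| $D_n,\ {}^2D_n$ | $t^2$ | $d_j$ even, $n\ge (t-1)^2+d_j/2$ |
| $\mathrm U_n$ | $t(t+1)/2$ | $d_j\equiv2 \pmod 4$, $n\ge (t-1)(t-2)/2+d_j/2$ |

A class is **reduced** if two conditions hold at each of its nodes: every component in the principal parablock is in the principal series, and no component is a cuspidal character of $E_8$ of positive defect.

For a reduced class $\mathfrak c$, let $E_\ell[\mathfrak c]$ be the set of $a\in E[\mathfrak c]$ which satisfy the following condition for every block $b$ containing a node of $\mathfrak c$:

**(D)** *some representative of $a$ centralises a defect group of $b$ and fixes the canonical character of its centraliser.*

This is a condition on root data (§2.3). If $a$ acts non-trivially on a factor with
$$(\text{type},d_j)=({}^3D_4,2),\quad({}^2E_6,3)\quad\text{or}\quad({}^2E_6,12),\tag{2}$$
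we also impose a condition (S) on finite parablocks, stated in §4.2. It is empty unless $G$ has a factor of type $D_4$ or $E_n$.

**Theorem 1.1.** *Let $G$ satisfy* (H), *and let $R=\overline{\mathbb F}_\ell$ or $\overline{\mathbb Z}_\ell$.*

1. *Each $E_\ell[\mathfrak c]$ is a group. Let $\mathcal A_\ell(\mathfrak c)\subset\mathcal A(\mathfrak c)$ be its twisted group algebra.*
2. *The blocks of $\mathrm{Rep}^0_R(G)$ are in bijection with the $E$-orbits of pairs $(\mathfrak c,\eta)$, where $\mathfrak c$ is reduced and $\eta\in\operatorname{Irr}\mathcal A_\ell(\mathfrak c)$.*
3. *The Bernstein component $(\mathfrak c,\xi)$ belongs to the block $(\mathfrak c,\eta)$ if and only if the restriction of $\xi$ contains a conjugate of $\eta$. Among the components of the block whose types are $\ell'$-characters, these are the ones of maximal dimension.*

**Corollary 1.2.** *For a tame group, with $p$ odd, $p\nmid|W|$ and $\ell\nmid pe|W|$, the blocks of the category of all smooth $R$-representations are indexed by the data $(\phi,I,[\mathfrak c,\eta])$, where $[\mathfrak c,\eta]$ is an orbit as above for $G_{\phi,I}$.*

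#### 1.2.3 Projective generators

Each block has a projective generator which is a finite sum of representations compactly induced from facet fixers (Proposition 3.1). That proposition holds for every $\ell\ne p$. We do not obtain the parametrisation when $\ell$ divides $e|W|$, so for these primes Cui's theorem is not contained in ours.

### 1.3 Examples

**Example 1.** Take $G=\mathrm{SL}_2(F)$ and the two supercuspidal representations $\tau^\pm$ induced from the cuspidal characters of degree $(q-1)/2$ at one vertex. Here $\mathsf H$ is a torus, and $E[\mathfrak c]=\mathbb Z/2$ acts by inversion on the norm one torus. So $\tau^+$ and $\tau^-$ lie in the same block exactly when $\ell\mid q+1$. This is the phenomenon described in [Cu23].

**Example 2.** In $\mathrm{Sp}_{2n}(F)$, the unipotent classes are indexed by pairs $(t,t')$ with $t(t+1)+t'(t'+1)\le n$. For even $d$, the table recovers Lanard's list of unipotent blocks. Now consider the Bernstein components of $\tau^\pm\otimes1$ on the Levi subgroup $\mathrm{SL}_2\times\mathrm{GL}_1^{n-1}$. For even $d$ their blocks may contain many other components. Theorem 1.1 shows that the two blocks are nevertheless distinct unless $\ell\mid q+1$.

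**Example 3.** Suppose that $d=1$, or that $d$ is odd and $G$ has no factor of exceptional type or of type $D_4$. Then every class is reduced.

### 1.4 Notation and strategy

Put $K=\overline{\mathbb Q}_\ell$, $\mathcal O=\overline{\mathbb Z}_\ell$ and $k=\overline{\mathbb F}_\ell$. We write $\mathsf G(q)$ for $\mathsf G(\mathbb F_q)$, and count ${}^3D_4$ as an exceptional type.

Section 3 identifies the blocks with the components of a graph. This adapts the method of idempotents on the building [MS10, La23] to full facet fixers. Clifford theory [Da73] then leaves two problems. One is to find a normal form for the components of the graph of nodes. The other is that a loop in this graph might permute the extensions of a character, and so merge blocks which no single finite group merges.

Both are solved by replacing a component $\rho_j$ with the trivial character. The main point, proved in Section 2, is that this operation lifts canonically to extensions of characters. Section 4 deduces the theorem.

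## 2 Finite reductive groups

### 2.1 Lusztig induction

Let $\mathsf G$ be connected reductive over $\mathbb F_q$, with $q$ odd and $\ell\nmid q|W_{\mathsf G}|$. Let a torus $\mathsf D$ act on $\mathsf G$ through the adjoint group, in such a way that $\tilde{\mathsf G}=\mathsf G\rtimes\mathsf D$ has connected centre. Let $\mathcal D$ be the $\ell'$-part of $\mathsf D(q)$, let $\mu\subset K^\times$ be the group of $|\mathcal D|$-th roots of unity, and put
$$N=(\mathsf G(q)\rtimes\mathcal D)\times\mu .$$
We only consider characters on which $\mu$ acts tautologically. The group $\tilde{\mathsf G}(q)$ is the product of $\mathsf G(q)\rtimes\mathcal D$ and a central $\ell$-group. Hence the $\ell'$-characters of $N$ are those of $\tilde{\mathsf G}(q)$.

Let $\hat N$ be an extension of a cyclic group $\langle a\rangle$, of order prime to $p\ell$, by $N$. We assume that the elements of the coset $Na$ act by an automorphism of $\tilde{\mathsf G}$ preserving $\mathsf G$, composed with $(x,z)\mapsto(x,z\omega(x))$ for some character $\omega:\mathcal D\to\mu$. Then $\hat N$ is the group of points of a reductive group with identity component $\mathsf G$ and with component group of order prime to $p\ell$.

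For a rational torus $S\subset\mathsf G$, write $N_S$ and $\hat N_S$ for its centralisers. Write $R_S$ and ${}^*R_S$ for Lusztig induction and restriction [DM94]. They are transitive and respect Lusztig series. For semisimple $t$, put $\mathsf C=C_{\mathsf G}(t)^\circ$ and $d_tf(u)=f(tu)$ for unipotent $u\in\mathsf C(q)$. The character formula [DM94, Proposition 2.6] gives
$$d_t\,{}^*R_S={}^*R_S\,d_t\quad(t\in\hat N_S),\qquad d_tR_Sf=\frac1{|\hat N_S|}\sum_{g\,:\,{}^gS\subset\mathsf C}\frac{|C_{\mathsf C}({}^gS)(q)|}{|\mathsf C(q)|}\,R_{{}^gS}\,d_t({}^gf).$$
These identities reduce the Mackey formula for $\hat N$ to the Mackey formula for the connected groups $\mathsf C$, which holds because $q>2$ [BM11]. See also [Ci24]. Thus
$$\langle R_Sf,R_{S'}f'\rangle=\sum_g\langle{}^*Rf,{}^*R\,{}^gf'\rangle_{\hat N_{S\cdot{}^gS'}},\tag{3}$$
where $g$ runs over the double cosets for which $S$ and ${}^gS'$ commute.

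The next lemma adapts an argument of [CE99].

**Lemma 2.1.** *The centraliser in $\hat N$ of an abelian $\ell$-subgroup $D$ is $\hat N_S$ for some torus $S\supset D$. For a block idempotent $B$ of $\hat N$ and an $\ell'$-character $\psi$, we have ${}^*R_S(B\psi)=\mathrm{Br}_D(B)\,{}^*R_S\psi$. In particular, $R_S$ sends an irreducible $\ell'$-character into a single block.*

*Proof.* By induction we may take $D=\langle x\rangle$. Since $\ell\nmid|W_{\mathsf G}|$, the group $C_{\mathsf G}(x)$ is a Levi subgroup whose connected centre contains $x$. The full centraliser of $x$ acts on this torus through an $\ell'$-group. Take for $S$ the identity component of the fixed points.

Let $f$ be a combination of $\ell'$-characters, and let $y\in\hat N_S$ be $\ell$-regular. Then
$$f(xy)={}^*R_Sf(xy)={}^*R_Sf(y).$$
If $f$ vanishes on $\ell$-regular elements, so does ${}^*R_Sf$, and letting $x$ vary gives $f=0$. So such combinations are determined by their values on $\ell$-regular elements. The two sides of the asserted identity agree on these elements by Brauer's second main theorem. ∎

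### 2.2 Jordan decomposition and parablocks

Fix an $\ell'$-series of $N$, represented by a pair $(\mathsf T,\theta)$ in $\tilde{\mathsf G}$. The group $\mathsf H$ has maximal torus $\mathsf T$, and its coroots are those killed by $\theta$. A rational torus $S$ of $[\mathsf H,\mathsf H]$ can be viewed in $\mathsf G$. It then determines a series of $N_S$ with endoscopic group $C_{\mathsf H}(S)$. We absorb the usual signs $\varepsilon_{\tilde{\mathsf G}}\varepsilon_{\mathsf H}$ into the characters.

**(J)** *Jordan decomposition commutes with Lusztig induction.*

For the Jordan decomposition of [DM90], this is [GM20, Theorems 4.7.2 and 4.7.5], subject to two comments.

First, the exceptional types are treated there for simple groups. The properties in [DM90] reduce the general case to isolated series. In types $E_6$ and $E_7$, an isolated series is either a twist of a series of the adjoint group, or has $\mathsf H$ of type $A$ and consists of uniform characters.

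Second, in $E_8$ with $\mathsf H=\mathsf H_1\mathsf H_2$ of type $A_1E_7$ or $A_2E_6$, the method leaves open an interchange of algebraically conjugate characters of $\mathsf H_2$. This can be absorbed in the labelling. Let $\chi$ have trivial $\mathsf H_1$-component. For the maximal torus of $\mathsf H_1$ of cycle type $y\in W_{\mathsf H_1}$, let $\lambda_y$ be the character of its centraliser whose induction contains $\chi$. By (3), the functions
$$|W_{\mathsf H_1}|^{-1}\sum_y\varphi(y)R\lambda_y\qquad(\varphi\in\operatorname{Irr}W_{\mathsf H_1})$$
are orthonormal. They are virtual characters, because each $\varphi$ is an integral combination of permutation characters on Young subgroups. Give them, and all the $\lambda_y$, the $\mathsf H_2$-label of $\lambda_1$, and do the same in intermediate Levi subgroups. Then (J) holds in the direction of $\mathsf H_1$. It follows in the direction of $\mathsf H_2$ by transitivity from $y=1$.

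**(B)** *The blocks partition the series into products of $d_j$-Harish-Chandra series. Let $(\mathsf L,\lambda)$ be the cuspidal pair of such a product. Then $D=Z(\mathsf L)(q)_\ell\cap\mathsf G$ is a defect group, and $\lambda$ labels the canonical character of $C_N(D)$. Every $\ell'$-character of the block occurs in $R\lambda$, and one occurs with multiplicity $\pm1$.*

See [BMM93, Theorems 3.2 and 5.24] and [CE99]. It also follows from the unipotent case, (J), Lemma 2.1 and Brauer's first main theorem. We write $D_j=D\cap\mathsf H_j$.

Call $\mathsf H_j$ **unitary** if it has type $B$, $C$, $D$ or ${}^2D$ with $d_j$ even, or type ${}^2A$ with $d_j\equiv2\pmod 4$. Call it **linear** if it is any other classical factor, or if $d_j=1$. The following facts are read from [La23, §3] and the tables of [BMM93].

**Fact 2.2.** *Let $\rho$ be a unipotent character of $\mathsf H_j$ of positive defect.*

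1. *If $\mathsf H_j$ is linear, the unipotent characters in the block of $\rho$ lie in one Harish-Chandra series.*
2. *Otherwise $\rho$ lies in the principal parablock, with exceptions only in the split types $E_6,E_7,E_8$. In each exception, the block of $\rho$ has non-cuspidal unipotent characters, and they lie in one Harish-Chandra series. Such a block has cuspidal unipotent characters only in type $E_8$.*
3. *In the cases* (2), *the principal parablock consists of the principal series and some cuspidal characters.*

### 2.3 Extensions of characters

Suppose that $a$ preserves the series. It then acts on $\mathsf H$ as an outer automorphism, and the labelling is equivariant by the uniqueness statement in [DM90]. By Lang's theorem, every rational element of the coset $W_{\mathsf H}a$ acting on a maximal torus is induced by an element of $Na$. So representatives of $a$ can be adjusted independently in the different factors. Condition (D) says that some such element centralises $D$ and fixes $\lambda$.

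For the rest of §2.3 and in §2.4, **$a$ has prime power order**. A hat on a character denotes an extension, and $\langle\ ,\ \rangle_a$ is the inner product on the coset $Na$.

Suppose that $\hat N_S$ meets $Na$, and that $\lambda\in\operatorname{Irr}N_S$ is $a$-stable. We say that $R_S$ is **pure** at $\lambda$ if, on $Na$,
$$R_S\hat\lambda=\sum_\chi\langle R_S\lambda,\chi\rangle\,\hat\chi$$
for suitable extensions $\hat\chi$ of the constituents of $R_S\lambda$. We then say that these $\hat\chi$ **match** $\hat\lambda$.

**Lemma 2.3.** *If $\chi$ is $a$-stable and $\langle R_S\lambda,\chi\rangle=\pm1$, then $\langle R_S\hat\lambda,\hat\chi\rangle_a\neq0$. Suppose that all constituents of $R_S\lambda$ are of this kind, and that every Galois conjugate of $\langle R_S\hat\lambda,R_S\hat\lambda\rangle_a$ is at most $\langle R_S\lambda,R_S\lambda\rangle$. Then $R_S$ is pure at $\lambda$.*

*Proof.* Let $\zeta$ be a root of unity of the same order as $a$. The coefficient $c=\langle R_S\hat\lambda,\hat\chi\rangle_a$ lies in $\mathbb Z[\zeta]$ and is congruent to the multiplicity modulo $1-\zeta$. So $c\neq0$. The average of $|c|^2$ over its Galois conjugates is therefore at least $1$, with equality only if $c$ is a root of unity.

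The bound on the norm forces equality for each constituent, and forces all other coefficients to vanish. By the congruence, $c$ is the multiplicity times a power of $\zeta$. ∎

In particular, by (3), an induction which does not change the endoscopic group is pure. We use this without further comment.

**Lemma 2.4.** *Let $S$ be split. Suppose that $\lambda$ is cuspidal in each factor of $\mathsf H$ which $S$ does not centralise. Then $R_S$ is pure at $\lambda$.*

*Proof.* The algebra $\operatorname{End}(R_S\lambda)$ is the Hecke algebra of a Coxeter group, with parameters different from $1$ [Lu84, Theorem 8.6]. Since $a$ centralises $S$, it preserves the line spanned by each standard generator. By the quadratic relation it fixes each generator. Hence it acts by a scalar on each multiplicity space. ∎

By transitivity, this matches extensions consistently throughout the Harish-Chandra series of $\lambda$, in all intermediate split Levi subgroups.

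**Lemma 2.5.** *If a block $b$ of $N$ is covered by $|a|$ blocks of $\hat N$, then $a$ satisfies* (D) *for $b$. This holds for $a$ of any order.*

*Conversely, suppose that* (D) *holds and that the $\ell'$-characters of $b$ are $a$-stable. Then $b$ is covered by $|a|$ blocks. Moreover, let $\rho'$ be a choice of components in $b$ outside a factor $i$. Then induction from $C_N(D_i)$ is pure at $\lambda_i\otimes\rho'$, and the matching extensions lie in one block.*

*Proof.* The characters of $\langle a\rangle$ permute the blocks covering $b$ transitively. Suppose that they do so freely. Applying $\mathrm{Br}_D$, we see that they permute freely the blocks of $C_{\hat N}(D)$ above $\lambda$. So the stabiliser of $\lambda$ in $C_{\hat N}(D)$ maps onto $\langle a\rangle$, which is (D).

Conversely, $R\hat\lambda$ is non-zero on $Na$, by (B) and Lemma 2.3. Hence the $|a|$ extensions of $\lambda$ are pairwise non-conjugate under the normaliser of $D$. Brauer's first main theorem gives $|a|$ blocks, and each contains exactly one extension of each character of $b$. The last assertion follows from Lemma 2.1. ∎

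**Lemma 2.6.** *Let $\chi_1,\chi_2$ lie in the same block and differ only in a linear factor $i$. Suppose that Lemma 2.4 applies to their cuspidal support. Suppose also that the converse in Lemma 2.5 applies to all blocks meeting this Harish-Chandra series, in all split Levi subgroups. Then extensions $\hat\chi_1,\hat\chi_2$ which match the same extension of the cuspidal support lie in the same block.*

*Proof.* The Levi subgroup $\mathsf L\cap\mathsf H_i$ is obtained from a split Levi subgroup of $\mathsf H_i$ by replacing some factors $\mathrm{GL}_r$ with Coxeter tori. Let $M\subset N$ be the corresponding split Levi subgroup, and let $L=C_M(D_i)$.

By Lemma 2.5, $R_L^M$ is pure at $\nu=\lambda_i\otimes\rho'$. Its constituents are given by hook partitions in the factors $\mathrm{GL}_r$. By (3), $R_L^M\hat\nu$ is killed by Harish-Chandra restriction to $\mathrm{GL}_{r-1}\times\mathrm{GL}_1$. The restrictions of two consecutive hooks share a constituent which occurs in no other hook. Hence all the extensions in $R^M_L\hat\nu$ match one extension of the cuspidal support.

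The same is then true of $R_L^N\hat\nu$. This induction factors through $C_N(D_i)$, so these extensions lie in one block by Lemma 2.5. ∎

### 2.4 Replacing a component by the trivial character

Let $\gamma$ be the automorphism of the Dynkin diagram of $\mathsf H_j$ induced by Frobenius.

**Definition 2.7.** We say that $a$ is **neutral** on $\mathsf H_j$ if it acts trivially on the diagram, or if $\mathsf H_j$ is unitary of type ${}^2A$ and $a$ acts as a power of $\gamma^d$. We say that $a$ is **special** on $\mathsf H_j$ if it acts non-trivially and $\mathsf H_j$ is as in (2).

Write $q_j=q^f$. On a unitary factor the order of $\gamma^d$ divides $f/\gcd(f,d)$. It is therefore prime to $d_j$, and in particular odd.

A neutral element satisfies (D) in the factor $j$ for every unipotent block. Indeed, suppose that it acts as $\gamma^i$ with $d\mid i$, and consider a torus of type $w$. The representative $(w\gamma)^i$ has $\ell'$-order and acts on the rational points of order $\ell$ by $q^{\pm i}=1$. It acts on Levi subgroups as a power of Frobenius, and so fixes their unipotent characters.

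Let $\chi^{(j)}$ be obtained from $\chi$ by replacing $\rho_j$ with $1$. Assume that $a$ is neutral on $\mathsf H_j$, and that $\mathsf H_j$ is not split of type $A$. We shall construct a bijection $\iota_j$ from the extensions of $\chi$ to those of $\chi^{(j)}$.

#### 2.4.1 Classical factors

Let $m$ be the order of $a$ on the diagram. Unipotent characters are labelled by $\beta$-sets or by symbols. The **admissible hooks** are:

- in type ${}^2A$, the hooks of length prime to $m$;
- in the other types, the $1$-hooks and all cohooks.

Each kind of hook corresponds to a Levi subgroup of $\mathsf H_j$, formed from one cycle of coordinates and a smaller classical group. We attach a torus $S$ to it. In types $B,C,D$ it is the torus of the cycle. In type ${}^2A$, we let the cyclic group generated by Frobenius act on the connected centre of the Levi subgroup, and take the connected fixed points of its subgroup of order $m$.

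Since the length is prime to $m$, a representative of $a$ centralises $S$, and $C_{\mathsf H_j}(S)$ is the given Levi subgroup. Iterating the construction gives the **hook tori**.

**Proposition 2.8.** *Let $\rho'$ be an $a$-stable choice of the components outside $j$, and fix an extension of $1\otimes\rho'$. Consider the characters $\lambda\otimes\rho'$ of $N$ and of the groups $N_S$, with $S$ a hook torus. They have a unique system of extensions, containing the given one, such that all inductions between these groups are pure and match these extensions.*

*Proof.* We omit $\rho'$ from the notation and argue by induction on the size of the classical group, keeping its coordinates in small rank. We use Asai's formula [GM20, §4.6]. For a single hook, $R_S\lambda$ is the sum, with signs, of the characters obtained by adding such a hook to $\lambda$. The two characters of a degenerate symbol occur with the same sign. Every character is reached from a torus by adding admissible hooks, which gives uniqueness.

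*Step 1: purity.* Let $S,S'$ be the tori of single hooks. By induction, each centraliser carries a system of extensions, unique up to a common twist.

In a term of (3) which meets our series, the two cycles are equal or disjoint. So $S\cdot{}^gS'$ is a hook torus. The term on the coset is the corresponding term for $N$, multiplied by the root of unity which compares the two systems on $N_{S\cdot{}^gS'}$.

Take $S=S'$ and the trivial character. All the terms for $N$ equal $1$, so Lemma 2.3 shows that $R_S$ is pure at $1$. Normalise each system so that its trivial character matches the given extension. By transitivity, all the comparison factors are then $1$. Hence
$$\langle R_S\hat\lambda,R_{S'}\hat\lambda'\rangle_a=\langle R_S\lambda,R_{S'}\lambda'\rangle\tag{4}$$
for all $\lambda,\lambda'$. By Lemma 2.3, $R_S$ is pure at every $\lambda$.

Each way of removing an admissible hook from a character $\rho$ now selects an extension of $\rho$. We must show that all removals select the same one. Normalise the symbols to have a fixed number of entries, and let $Q(\rho)$ be the sum of the squares of the entries. We use descending induction on $Q$. The trivial character is settled by the normalisation.

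*Step 2: removals which lower different entries.* Suppose that $\lambda$ is obtained from $\rho$ by lowering $x$ to $y=x-h$, and $\lambda'$ by lowering $x'$ to $y'=x'-h'$, with $x\ne x'$. A common constituent $\rho^*$ of $R_S\lambda$ and $R_{S'}\lambda'$ is obtained by raising entries $u$ and $u'$. Comparing generating polynomials of entries gives
$$(X^u-X^y)(X^h-1)=(X^{u'}-X^{y'})(X^{h'}-1).$$
If $u<y$, the leading terms are $-X^x$ and $-X^{x'}$, which is impossible. If $u>y$, then $Q(\rho^*)>Q(\rho)$, and $\rho^*$ contributes equally to both sides of (4).

There remain the constituents with the same entries as $\rho$. We claim that they all contribute with the same sign to the right side of (4). There are at most two. If there are two, we are in type $D$ or ${}^2D$, in one of the following cases.

- They are the two characters of a degenerate symbol. Then the claim is clear.
- The symbol $\rho^*$ is obtained from $\rho$ by switching the rows of the unrepeated entries $x,y$, and also by switching those of $x',y'$. Then $x,y,x',y'$ are all the unrepeated entries, so the family of $\rho$ has four members. The characters $\lambda,\lambda'$ form families by themselves, and so are uniform. Hence the parts $\pm\rho\pm\rho^*$ of their inductions are uniform. If the claim failed, $\rho$ would be uniform. No member of a family of size four is uniform.

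By (4), a sum of roots of unity now equals the number of its terms. So each is $1$, and the two removals agree. It follows that all removals agree as soon as two different entries can be lowered.

*Step 3: only one entry $x$ can be lowered.* The moves of length one are admissible. So are the $2$-hooks in type ${}^2A$, and the $2$-cohooks in the other types. In type ${}^2A$ this forces $\rho=1$.

For symbols, every non-zero entry $z\ne x$ has $z-1$ repeated. If $x+1$ is an entry, the absence of a $2$-cohook there forces $\rho=(1,2;0,1)$, the Steinberg character of $D_2$. Otherwise $\rho$ is trivial, or has symbol $(0,x;x)$ or $(x;x)$.

In the non-trivial cases, $\rho$ is the unique constituent of smallest $Q$ in a Harish-Chandra induction $R_M1$. Here $M$ is the split torus of $D_2$ in the first case, and has type $\mathrm{GL}_n$ in the other two. Lemma 2.4 gives the principal series a system of extensions, and by transitivity every removal of a $1$-hook selects this system.

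For a cohook, (3) gives $\langle R_M\hat1,R_S\hat\lambda\rangle_a=0=\langle R_M1,R_S\lambda\rangle$, since the tori of $M$ have no negative cycle. The common constituents other than $\rho$ have larger $Q$. So the cohook selects the same extension of $\rho$. ∎

We let $\iota_j$ send the extension of $\rho_j\otimes\rho'$ in this system to the given extension of $1\otimes\rho'$.

#### 2.4.2 Exceptional factors

Let $\mathsf K$ be the $\mathbb F_q$-simple factor of $\mathsf G$ whose roots include those of $\mathsf H_j$. Choose a representative of $a$ which fixes $(\mathsf T,\theta)$ and a positive system of $\mathsf H$. On the roots of $\mathsf K$ it acts through an automorphism of the extended Dynkin diagram of the dual group, and this automorphism fixes the subdiagram of $\mathsf H_j$ pointwise.

In the exceptional types and in type $D_4$, the fixed nodes of a non-trivial automorphism form a diagram of type $A$. So the automorphism is trivial, and we may choose the representative to centralise $\mathsf K$.

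It then acts on the part $N_{\mathsf K}$ of $N$ coming from $\mathsf K\,Z(\tilde{\mathsf G})$ by $x\mapsto xz(x)$, with $z(x)$ central. As it fixes $\theta$, the central character of the series kills $z(x)$. Modulo the kernel of that character, $\hat N$ is therefore a central product of $N_{\mathsf K}$ and another group, and $\hat\chi=\chi_{\mathsf K}\otimes\hat\psi$. We define $\iota_j$ by keeping $\hat\psi$. All inductions inside $\mathsf K$ are pure and keep $\hat\psi$.

#### 2.4.3 Compatibilities

Call a maximal torus $y$ of $\mathsf H_j$ **admissible** if it is the centraliser of a hook torus $S_y$. In the exceptional case every $y$ is admissible, with $S_y=y$. By construction and transitivity, for any torus $S\supset S_y$ and any function $f$ on the coset in the series,
$$\langle R_Sf,\hat\chi\rangle_a=\langle R_y1,\rho_j\rangle\,\langle R_Sf,\iota_j\hat\chi\rangle_a.\tag{5}$$
Every $\rho_j$ occurs in $R_y1$ for some admissible $y$. In type ${}^2A$, use cycles of length one. In the other types, use an elliptic torus of the cuspidal support.

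**Proposition 2.9.**

1. *The map $\iota_j$ commutes with the matching of Lemma 2.4 from the cuspidal support. There it is applied to the cuspidal factor inside $\mathsf H_j$, and it is the identity if there is no such factor.*
2. *It commutes with every induction in the other factors which is pure for all choices of $\rho_j$. In particular, $\iota_i\iota_j=\iota_j\iota_i$.*
3. *Suppose that $\mathsf H_j$ is not linear, and that $\chi_1,\chi_2$ lie in one block and differ only at $j$. Under the hypotheses of the converse in Lemma 2.5, if $\iota_j\hat\chi_1=\iota_j\hat\chi_2$, then $\hat\chi_1$ and $\hat\chi_2$ lie in one block.*

*Proof.* For (1) and (2), let the induction start from $(M,\hat\lambda)$. Choose an admissible torus $y$ in $M$ for which the relevant component of $\lambda$ has non-zero multiplicity. Completed by split cycles if necessary, it is admissible in $\mathsf H_j$.

Induce from $C_M(S_y)$ to $M$. The result is $\sum_\nu\langle R_y1,\nu\rangle\hat\nu$, where all the $\hat\nu$ have the same image under $\iota_j$. Now induce to $N$. Only $\nu=\lambda$ contributes to $\chi$, and only $\nu=\lambda^{(j)}$ contributes to $\chi^{(j)}$. Comparing these two non-zero coefficients with (5) proves the assertion.

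For (3), the Levi subgroup of the $d_j$-cuspidal pair is, in the classical case, obtained by removing hooks or cohooks of length $d_j/2$. These are admissible. The hook torus contains $D_j$, because the subgroup of order $m$ used to define it lies in the group generated by the $d$-th power of Frobenius. So $\hat\chi_1$ and $\hat\chi_2$ match the same extension on $C_{\hat N}(D_j)$. This also holds in the exceptional case. Now apply Lemma 2.5. ∎

### 2.5 Automorphisms which centralise defect groups

**Lemma 2.10.** *Let $\mathsf H_j$ be non-linear, with $\ell$ dividing $|\mathsf H_j(q)|$, and let $a$ act on it as $\gamma^i$. Assume the following.*

- *For each standard split Levi subgroup $\mathsf M$ of $\mathsf H_j$, some element of $W_{\mathsf M}\gamma^i$ centralises a Sylow $\ell$-subgroup of $\mathsf M(q)$.*
- *The permutation of the simple components induced by $a$ is trivial in the exceptional types, and has $2$-power order in types $B,C,D$.*

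*Then $a$ is neutral or special on $\mathsf H_j$.*

*Proof.* The split exceptional types are immediate, and we exclude the cases (2). Let $r$ be the order of $\gamma$. On a torus of type $w$ containing the Sylow subgroup, $(w\gamma)^i$ acts on the points of order $\ell$ as the scalar $q^{\pm i}$. So this scalar is induced by an element of $W_{\mathsf M}$. Choose $\mathsf M$ as follows.

- In types ${}^2A$, $B$, $C$ and split $D$, take $\mathsf M=\mathsf H_j$.
- In type ${}^2D$, and in type ${}^2E_6$ with $d_j=2,4,6,8$, take $\mathsf M$ of type ${}^2D_{d_j/2}$.
- In type ${}^2E_6$ with $d_j=10$ or $18$, take $\mathsf M=\mathsf H_j$.
- In type ${}^3D_4$ with $d_j=3,6,12$, take respectively the torus, $A_1(q_j^3)$, and the whole group.

In each case the scalars in the relative Weyl group lie in $\langle q^r\rangle$. After changing $i$ modulo $r$, we therefore have $d\mid i$.

In type ${}^2A$ this is neutrality. In types $B,C,D$, the automorphism $\gamma^i$ has odd order, so it is trivial by the second assumption. In the twisted exceptional types it fixes the components. Since the order of the twist divides $d_j$, it is again trivial. ∎

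## 3 The building and the group $E$

### 3.1 Blocks as components of a graph

For a facet $\sigma$ of the extended building, let $\hat G_\sigma$ be its pointwise fixer. Let $G_\sigma^+$ be the pro-$p$ radical of the parahoric subgroup, and put $\Gamma_\sigma=\hat G_\sigma/G_\sigma^+$. If $\tau\subset\bar\sigma$, the image of $\hat G_\sigma$ in $\Gamma_\tau$ is an extension of $\Gamma_\sigma$ by a unipotent radical $U$.

Form a graph on the $G$-conjugacy classes of pairs $(\sigma,\psi)$ with $\psi\in\operatorname{Irr}\Gamma_\sigma$. Join two pairs if one occurs in the $U$-invariants of the other (adjacency), or if they lie in the same $\ell$-block. For a component $Y$, let $e_{Y,\sigma}\in\mathcal O\Gamma_\sigma$ be the sum of the corresponding central idempotents.

**Proposition 3.1.** *For any $G$ and any $\ell\ne p$, the components $Y$ index the blocks of $\mathrm{Rep}^0_R(G)$. The block of $Y$ has the projective generator*
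$$P_Y=\bigoplus_\sigma\operatorname{ind}_{\hat G_\sigma}^G\big(R\Gamma_\sigma\,e_{Y,\sigma}\big),$$
*where $\sigma$ runs over the faces of a chamber. The same holds over $K$ if only adjacency is used.*

*Proof.* The $P_Y$ are projective and together generate the category.

*Orthogonality.* Suppose that $e_{\psi'}e_\psi\ne0$ in the Hecke algebra over $K$, for pairs at facets $\sigma$ and $\sigma'$. Let $\sigma_1$ be the next facet on a geodesic from $\sigma$ to $\sigma'$. Then $G_{\sigma_1}^+\subset G_{\sigma'}^+G_\sigma^+$ by [SS97, Proposition I.3.1]. So $e_{\psi'}e_{\psi_1}e_\psi\neq0$ for some $\psi_1\in\operatorname{Irr}\Gamma_{\sigma_1}$. By induction, $\psi$ and $\psi'$ are joined by adjacencies. Hence $e_{Y',\sigma'}\,g\,e_{Y,\sigma}=0$ for $Y\ne Y'$ and all $g\in G$. This identity persists over $R$, and the category is a product over $Y$.

*Indecomposability.* Let $z$ be a central idempotent of the category over $k$ or $K$. We first show that $z$ is a scalar on $\operatorname{ind}V$ for every simple $\Gamma_\sigma$-module $V$. By Frobenius reciprocity we may assume that $V$ is cuspidal.

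Let $M$ be the Levi subgroup attached to $\sigma$, and put $\Pi=\operatorname{ind}_{\hat G_\sigma\cap M}^MV$. Depth zero covers give $\operatorname{ind}V\simeq i_P\Pi$ ([Mo99], [Dat09, §§3 and 6], [Bl05]). The algebra $\operatorname{End}_M(\Pi)$ is a twisted group algebra of a lattice, and so is a domain.

Let $\Lambda$ be the lattice of values at a uniformiser of the cocharacters of the split centre of $M$. Then $\Pi$ is free over the group algebra of $\Lambda$, and $z$ commutes with the induced action of $\Lambda$ on $i_P\Pi$. The corresponding map $r_Pi_P\Pi\to\Pi$ therefore kills the terms $w\ne1$ of the geometric lemma, on which the two actions of $\Lambda$ differ by $w$. So $z$ comes from $\operatorname{End}_M(\Pi)$, and is $0$ or $1$.

Every $\Gamma_\sigma$-module $V$ is functorially a direct summand of the restriction of $\operatorname{ind}V$. So two simple modules with different scalars have no non-split extension, and the scalar is constant on blocks of $\Gamma_\sigma$. Adjacent blocks give a non-zero map between the induced projectives. Hence $z$ is a scalar on $P_Y$. The case of $\mathcal O$ follows by reduction to $k$, since $P_Y$ is $\mathcal O$-free. ∎

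We may keep only the $\ell'$-characters in this graph. Indeed, a non-zero projective character of a connected finite reductive group pairs non-trivially with some $R_{\mathsf T}\theta$, because the regular character is uniform. It then pairs non-trivially with $R_{\mathsf T}\theta_{\ell'}$. So every non-zero projective character of $\Gamma_\sigma$ has an $\ell'$-constituent. Applying this to the block summands of Harish-Chandra inductions of projectives shows that adjacent blocks contain adjacent $\ell'$-characters.

### 3.2 A simultaneous regular embedding

Fix a chamber $C$ in the apartment of a maximal split torus. Let $\mathbf T$ be the centraliser of a maximal unramified torus containing that split torus. Let $\Delta$ be the set of simple affine roots over the maximal unramified extension, with its Frobenius action.

The torus $\mathsf D=\mathbb G_m^\Delta$ acts on the reductive quotient $\mathsf G_\sigma$ at each face of $C$ by scaling the simple root subgroups. These actions are compatible with the inclusions of Levi subgroups. Each $\mathsf G_\sigma\rtimes\mathsf D$ has connected centre. Define $\mathcal D$, $\mu$ and $N_\sigma$ as in §2.1, and put $\mathcal D^\vee=\operatorname{Hom}(\mathcal D,\mu)$.

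Let $\mathcal N$ be the stabiliser of $C$ in $N_G(\mathbf T)$. It maps onto $\Omega$, and $\Gamma_\sigma$ is generated by $\mathsf G_\sigma(q)$ and the image of $\mathcal N\cap\hat G_\sigma$. The group $\mathcal N$ permutes $\Delta$, and so acts on the Heisenberg group $\mathcal H=(\mathcal D\times\mu)\rtimes\mathcal D^\vee$. Let $\mathcal H$ act on $\mathsf G_\sigma$ through $\mathcal D$, and enlarge $\Gamma_\sigma$ to
$$\Gamma_\sigma^\sharp=(\mathsf G_\sigma(q)\rtimes\mathcal H)\cdot\Gamma_\sigma .$$
Then $N_\sigma$ is normal in $\Gamma^\sharp_\sigma$. The quotient $E_\sigma$ is a subgroup of $E=\mathcal D^\vee\rtimes\Omega$, and has order prime to $p\ell$ by (H).

Let $\epsilon$ be the idempotent of the character of $\mu\times\mathcal D^\vee$ which is tautological on $\mu$ and trivial on $\mathcal D^\vee$. It commutes with $\Gamma_\sigma$, and $\epsilon\,\mathcal O\Gamma_\sigma^\sharp\,\epsilon\simeq\mathcal O\Gamma_\sigma$. It has rank one in the part of $\mathcal O\mathcal H$ where $\mu$ acts tautologically, which is a matrix algebra. So it defines a Morita equivalence commuting with $U$-invariants. We may thus replace $\Gamma_\sigma$ by $\Gamma_\sigma^\sharp$ in Proposition 3.1.

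**Lemma 3.2.** *An element of $E_\sigma$ preserving a series fixes each exceptional simple component of $\mathsf H$. It permutes the components not of type $A$ by a permutation of $2$-power order.*

*Proof.* The group $\Omega$ preserves each connected component of $\Delta$. A proper subdiagram of a connected affine diagram has at most two components not of type $A$, and at most one in the exceptional types and in $\tilde D_4$. Apply this first to $\mathsf G_\sigma$, and then to $\mathsf H$ inside each component of $\mathsf G_\sigma$. ∎

### 3.3 Clifford theory

Join two nodes if they are adjacent or lie in the same block. A **linkage class** is a component of the resulting graph. A **parablock** at $\tau$ is a component of the subgraph on the faces $\sigma$ with $\tau\subset\bar\sigma$.

For a node $\chi$, let $\mathcal A(\chi)$ be the centraliser of $N_\sigma$ in $e_\chi K\Gamma_\sigma^\sharp e_\chi$. It is a twisted group algebra of the stabiliser of $\chi$ in $E_\sigma$.

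For a block $b$ of $N_\sigma$, consider the centraliser of $N_\sigma$ in $b\,\mathcal O\Gamma_\sigma^\sharp\,b$. By [Da73], the degrees which contain a unit form a group $E[b]$, and the other homogeneous components lie in the radical. As $\ell\nmid|E_\sigma|$, the homogeneous units of finite $\ell'$-order span a twisted group algebra of $E[b]$. This algebra is separable and maps onto the quotient by the radical. It therefore contains the idempotents defined by the blocks covering $b$. Let $\mathcal A(b)$ be its $K$-span.

Let $X$ be a class, a parablock or a linkage class. Define $\mathcal A(X)$ to be the algebra of families $(f_\chi)\in\prod_{\chi\in X}\mathcal A(\chi)$ such that:

- for adjacent nodes $(\tau,\chi)$ and $(\sigma,\chi')$, we have $f_\chi x=xf_{\chi'}$ for all $x\in e_\chi KN_\tau e_Ue_{\chi'}$;
- if $X$ is a parablock or a linkage class, the $f_\chi$ with $\chi$ in a block $b$ come from one element of $\mathcal A(b)$.

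These conditions are homogeneous for the grading by $E$. A homogeneous family which is non-zero at one node is invertible at every node. So $\mathcal A(X)$ is a twisted group algebra of a finite subgroup $E[X]\subset E$.

**Lemma 3.3.** *The components of the graph of §3.1 correspond to the $E$-orbits of pairs $(\beta,\eta)$, where $\beta$ is a linkage class and $\eta\in\operatorname{Irr}\mathcal A(\beta)$. For adjacency alone, the same holds with classes in place of linkage classes.*

*Proof.* An $\Omega$-stable set of characters of the $\Gamma_\sigma^\sharp$ is the same as an $E$-invariant family of idempotents $f_\chi$. The set is closed under adjacency, respectively under blocks, exactly when the first, respectively the second, condition holds.

So the unions of components above the orbit of $X$ are the idempotents of $\mathcal A(X)$ which are invariant under the stabiliser of $X$. These are central, since $E[X]$ acts through conjugation by homogeneous units. The minimal ones correspond to the orbits on $\operatorname{Irr}\mathcal A(X)$. ∎

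Applying the same argument to $\langle a\rangle$ gives a criterion. We have $a\in E[X]$ if and only if $a$ lies in $E_\sigma$ and fixes $\chi$ at every node of $X$, and there are extensions $\hat\chi$ with the following properties:

- adjacent extensions match;
- if $X$ is a parablock or a linkage class, each block $b$ is covered by $|a|$ blocks, and the $\hat\chi$ with $\chi\in b$ lie in one of them.

## 4 Decomposition

### 4.1 Reduced classes

We first delete the nodes having a component which is a cuspidal character of $E_8$, of positive defect, outside the principal parablock. Such a factor $E_8$ is a direct factor of $\Gamma_\sigma^\sharp$. By Fact 2.2, we can replace the component with a fixed non-cuspidal character of its block. This maps edges to edges and keeps each node in its block, and it does the same for extensions. The deletion therefore changes neither the set of linkage classes nor the groups $E[\beta]$.

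Call a factor **essential** at a node if its component is not in the principal series. A split Levi subgroup of an $\mathbb F_q$-simple group has at most one factor which is not split of type $A$. So adjacency gives a bijection between essential factors.

An essential factor is **soft** if some chain of adjacencies carries it to a factor whose component is in the principal parablock. Thus a class is reduced exactly when it has no soft factor.

**Proposition 4.1.** *Starting from a node $\chi$, replace soft components by $1$ until none is left. The set $J(\chi)$ of replaced factors, and hence the resulting node $\chi^\flat$, does not depend on the order. Each linkage class $\beta$ contains exactly one reduced class, and this class contains $\chi^\flat$ for all $\chi\in\beta$.*

*Proof.* Follow an essential factor $j$ along a chain of adjacencies, and replace its component by $1$ at each node. Consecutive nodes still have a common cuspidal support, and the other essential factors correspond as before. This has two consequences.

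First, if $j$ is soft then $\chi^{(j)}$ is linked to $\chi$. Indeed, the two ends of the chains are linked through the principal parablock.

Second, if $i\ne j$ is soft at $\chi$, it remains soft at $\chi^{(j)}$. So $J(\chi)$ does not depend on the order, and it is compatible with adjacency.

It remains to see that the class of $\chi^\flat$ is constant on a block. We may change one component at a time. By Fact 2.2, the two components either lie in one Harish-Chandra series, or both lie in the principal parablock. In the first case the two nodes are in the same class. In the second, both have the same reduced class as $\chi^{(j)}$. ∎

### 4.2 The blocks of $\mathrm{Rep}_R(G)$

Let $\mathfrak c$ be the reduced class of a linkage class $\beta$. The condition announced in the introduction is:

**(S)** *$a\in E[\mathcal P]$ for every parablock $\mathcal P\subset\beta$ containing a node with a factor on which $a$ is special.*

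**Theorem 4.2.** $E[\beta]=E_\ell[\mathfrak c]$.

*Proof.* An element of $E[\beta]$ lies in $E[\mathfrak c]$ and satisfies (S). It satisfies (D) by Lemma 2.5.

Conversely, let $a\in E_\ell[\mathfrak c]$. The defining conditions pass to powers of $a$, and $E[\beta]$ is a group. So we may assume that $a$ has prime power order.

*Step 1: the action on the factors.* At a node of $\mathfrak c$, let $\rho_j$ be in the principal series. As $a\in E[\mathfrak c]$, it centralises the split centre of the cuspidal support. It therefore preserves each Frobenius orbit on the diagram of $\mathsf H_j$, and so acts as a power of $\gamma$.

The trivial characters of the split Levi subgroups of $\mathsf H_j$ give nodes of $\mathfrak c$. By (D) at these nodes and Lemma 3.2, we can apply Lemma 2.10. So $a$ is neutral or special on $\mathsf H_j$ whenever this factor is non-linear and of order divisible by $\ell$.

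Now let $\chi\in\beta$ and $j\in J(\chi)$. Apply $\flat$ to a chain which shows that $j$ becomes soft. By the previous paragraph, $a$ is neutral or special on the factor at the end of the chain.

- If it is special, the component there was cuspidal by Fact 2.2(3). Types ${}^3D_4$ and ${}^2E_6$ do not occur in proper split Levi subgroups of $\mathbb F_q$-simple groups. So the factor is the same along the whole chain.
- Suppose that it is neutral. At each stage $a$ acts as a power of $\gamma$, and this power is determined by its restriction to the cuspidal factor. So it is neutral along the whole chain.

Hence $a$ is neutral or special on each $j\in J(\chi)$.

*Step 2: the local conditions hold throughout $\beta$.* The nodes $\chi$ and $\chi^\flat$ have the same face and the same series. Powers of $\gamma$ fix all unipotent characters. So $a$ lies in $E_\sigma$ and fixes $\chi$.

Condition (D) passes from the block of $\chi^\flat$ to that of $\chi$. Indeed, a neutral factor satisfies it for every block, and in the cases (2) the cuspidal characters of positive defect lie in the principal block. Thus Lemmas 2.4–2.6 apply at every node of $\beta$.

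For a special factor whose component is in the principal parablock, define $\iota_j$ by transporting extensions inside the parablock of the node. This is well defined by (S), which also gives the properties (1) and (3) of Proposition 2.9.

Two such maps commute, because all the nodes involved lie in one parablock. Such a map is a composite of matchings from Lemmas 2.4 and 2.5. By Proposition 2.9(2), it therefore commutes with the maps attached to neutral factors.

*Step 3: a global choice of extensions.* Since $a\in E[\mathfrak c]$, we can choose matching extensions on $\mathfrak c$. For $\chi\in\beta$, define $\hat\chi$ by
$$\Big(\prod_{j\in J(\chi)}\iota_j\Big)\hat\chi=\widehat{\chi^\flat}.$$
Adjacent nodes have a common cuspidal support. So their extensions match, by Proposition 2.9(1).

Let $\chi_1\ne\chi_2$ lie in one block and differ only at a factor $i$. We show that $\hat\chi_1$ and $\hat\chi_2$ lie in one block. If $\mathsf H_i$ is linear, this is Lemma 2.6. Otherwise there are two cases.

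Suppose that the two components lie in the principal parablock. Step 1, applied at $\chi_1^\flat$, shows that $\iota_i$ is defined. For $r=1,2$, the extension $\iota_i\hat\chi_r$ is the chosen extension of $\chi_1^{(i)}=\chi_2^{(i)}$. If $i$ is essential at $\chi_r$, this follows from the definition and the commutation of the maps $\iota$. If not, it follows from Proposition 2.9(1).

Suppose instead that they lie outside the principal parablock. By Fact 2.2, they lie in one non-cuspidal Harish-Chandra series of $E_6$, $E_7$ or $E_8$. Then $a$ acts trivially on this factor. In type $E_6$, this is because it centralises the split centre of the cuspidal support, which has type $D_4$. So $\iota_i$ is defined, and Proposition 2.9(1) gives $\iota_i\hat\chi_1=\iota_i\hat\chi_2$.

In both cases Proposition 2.9(3) applies. By the criterion in §3.3, $a\in E[\beta]$. ∎

*Proof of Theorem 1.1 and Corollary 1.2.* By Proposition 3.1 and Lemma 3.3, the blocks correspond to the $E$-orbits of pairs $(\beta,\eta)$ with $\eta\in\operatorname{Irr}\mathcal A(\beta)$. Proposition 4.1 identifies linkage classes with reduced classes, equivariantly. By Theorem 4.2, restriction to $\mathfrak c$ identifies $\mathcal A(\beta)$ with $\mathcal A_\ell(\mathfrak c)$. This proves parts 1 and 2.

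The first assertion of part 3 follows by comparing idempotents in $\mathcal A(\mathfrak c)$. The dimension of a Bernstein component is the split rank of the centre of its cuspidal support. Each replacement in §4.1 strictly increases this rank, which gives the second assertion. The corollary follows from the equivalence (1). ∎

**Remark 4.3.** Condition (S) can be decided inside the individual finite groups $\Gamma_\sigma^\sharp$. We have not tabulated it in the three cases (2). In all other cases, (D) alone defines $E_\ell[\mathfrak c]$ inside $E[\mathfrak c]$.
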